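\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathbf A}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\res}{\mathbin{\llcorner}}

\begin{document}

\title[Hexagonal crack patterns]{Hexagonal crack patterns for the Griffith energy of a shrinking film and its adaptive finite element approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the crack pattern selected by the two-dimensional Griffith energy of a film which shrinks on an elastic foundation. As the load tends to infinity, the minimal energy is asymptotic to that of a regular honeycomb of explicit size, and around most points the cracks of minimizers converge to this honeycomb. The cracks are unrestricted and Hooke's tensor is arbitrary. The same holds for the adaptive finite element energies of Babadjian and Bonhomme, as soon as the mesh is fine compared with the hexagons. The core of the proof is a sharp isoperimetric inequality for planar networks whose cells have arbitrary shapes and areas. Its proof is elementary, and it contains the honeycomb theorem of Hales.
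\end{abstract}

\maketitle

\section{Introduction}

\subsection{Crack patterns in the variational approach to fracture}

In the theory of Francfort and Marigo \cite{FM}, a crack is found by minimizing the sum of an elastic energy and a multiple of its length. Its shape is not prescribed, so the theory should predict it. A standard test is a film which shrinks on a substrate, like a drying layer of paint or a cooling glaze. If the film occupies a bounded Lipschitz open set $\Om\subset\R^2$, a displacement $u\in GSBD^2(\Om)$ has energy
\begin{equation}\label{eq:G}
\G_t(u):=\int_\Om \A\big(e(u)+tI\big):\big(e(u)+tI\big)\,dx+k\int_\Om|u|^2\,dx+\mu\,\HH^1(J_u).
\end{equation}
Here $e(u)$ is the strain, the jump set $J_u$ is the crack, and $\A$ is a symmetric positive definite tensor acting on symmetric matrices. The load $t>0$ is the amount of shrinkage, $k>0$ is the stiffness of the foundation and $\mu>0$ is the toughness. For this model we refer to \cite{XH,LBMM,LBBHM}; the last two papers also allow the film to debond.

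In one dimension the optimal cracks are equally spaced \cite{LBMM}. In two dimensions, numerical minimization produces hexagonal networks \cite{LBBHM}, and similar cells appear in computations of thermal shocks \cite{BMMS}. To our knowledge, no such network has been proved to be optimal, even asymptotically. The analysis of the Griffith energy has dealt with existence, approximation and local regularity (see \cite{DM,BB,LLN} and their references), which do not determine the overall shape of the crack.

\subsection{Approximation of the Griffith energy}

A computed pattern is significant only if the discretization favours no direction. Chambolle and Dal Maso \cite{CDM} achieved this for the Mumford--Shah functional by optimizing over the mesh, and Babadjian and Bonhomme \cite{BB} did so for the Griffith energy. Crismale, Friedrich and Seutter \cite{CFS} extended the latter result to quasi-static evolutions.

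We use the setting of \cite{BB}. Fix $0<\theta_0\le45^\circ-\arctan(1/2)$ and a function $\omega(\e)\ge6\e$ which tends to $0$ with $\e$. Let $V_\e(\Om)$ be the set of continuous maps $\Om\to\R^2$ which are piecewise affine on some conforming triangulation covering $\Om$, with edge lengths in $[\e,\omega(\e)]$ and angles at least $\theta_0$. Let $f:[0,\infty)\to[0,\infty)$ be continuous and nondecreasing, with $f(0)=0$, $f'(0)=1$ and $f(\infty)=\kappa\in(0,\infty)$. For $u\in V_\e(\Om)$ set
\begin{equation}\label{eq:Ge}
\G_{t,\e}(u):=\frac1\e\int_\Om f\Big(\e\A\big(e(u)+tI\big):\big(e(u)+tI\big)\Big)\,dx+k\int_\Om|u|^2\,dx .
\end{equation}
This is the discrete version of \eqref{eq:G} for $\mu=\kappa\sin\theta_0$, and $\mu$ has this value whenever \eqref{eq:Ge} is considered.

\subsection{Our results}

A \emph{honeycomb} is a tiling $\mathscr H$ of the plane by congruent regular hexagons. We write $\Gamma_{\mathscr H}$ for the union of its edges and $c_{\mathscr H}(y)$ for the centre of the hexagon containing $y$. The displacement $t(c_{\mathscr H}(y)-y)$ lets each hexagon shrink freely about its centre. If the hexagons have side $\ell$, its energy per unit area is $2\mu/(\sqrt3\,\ell)+\frac5{12}kt^2\ell^2$. The best side and the resulting energy are
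\[
\ell_t:=\Big(\frac{4\sqrt3\,\mu}{5kt^2}\Big)^{1/3},\qquad C_{\rm hex}\,t^{2/3},\quad\text{where }C_{\rm hex}:=\Big(\frac{15}4\,k\mu^2\Big)^{1/3}.
\]

\begin{defn}\label{def:hex}
Let $u_t\in L^2(\Om;\R^2)$ and let $m_t$ be measures on $\Om$. Given $R,\eta>0$, a point $x$ is \emph{hexagonal} if $B:=B_{R\ell_t}(x)\subset\Om$ and there is a honeycomb $\mathscr H$ of side $\ell_t$ such that
\[
\int_B\big|u_t(y)-t(c_{\mathscr H}(y)-y)\big|^2dy<\eta\,t^2\ell_t^4,\qquad
\sup_\phi\Big|\int\phi\,dm_t-\int_{\Gamma_{\mathscr H}}\phi\,d\HH^1\Big|<\eta\,\ell_t .
\]
The supremum is over the $(1/\ell_t)$-Lipschitz functions which vanish outside $B$. The family $(u_t,m_t)$ is \emph{asymptotically hexagonal} if, for all $R$ and $\eta$, the area of the set of hexagonal points tends to $|\Om|$ as $t\to\infty$.
\end{defn}

\begin{thm}\label{thm:main}
We have
\[
\lim_{t\to\infty}t^{-2/3}\min\G_t=C_{\rm hex}|\Om|.
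\]
If $\G_t(u_t)\le\min\G_t+o(t^{2/3})$, then $(u_t,\HH^1\res J_{u_t})$ is asymptotically hexagonal.
\end{thm}

\begin{thm}\label{thm:discrete}
Let $\e_t>0$ satisfy $\omega(\e_t)/\ell_t\to0$. Then
\[
\lim_{t\to\infty}t^{-2/3}\inf\G_{t,\e_t}=C_{\rm hex}|\Om|.
\]
If $\G_{t,\e_t}(u_t)\le\inf\G_{t,\e_t}+o(t^{2/3})$, then $(u_t,m_t)$ is asymptotically hexagonal, where
\[
m_t:=\frac1{\mu\e_t}\,f\Big(\e_t\A\big(e(u_t)+tI\big):\big(e(u_t)+tI\big)\Big)\LL^2 .
\]
\end{thm}

Thus neither the pattern nor its size depends on $\A$. Both theorems rest on the following inequality, whose constant is optimal, as large pieces of a honeycomb show.

\begin{thm}\label{thm:geo}
Let $W$ be an open square and let $K$ be a finite union of segments with $\partial W\subset K\subset\overline W$. Then, for every $\Lambda>0$,
\[
\HH^1(K)+\Lambda\sum_F\min_{b\in\R^2}\int_F|y-b|^2\,dy\ \ge\ \Big(\frac{15\Lambda}4\Big)^{1/3}|W|,
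\]
where the sum is over the connected components $F$ of $W\setminus K$.
\end{thm}

The rigidity of the pattern also shows that irreversibility has a cost of leading order.

\begin{cor}\label{cor:irr}
Let $K_t\subset\Om$ be Borel sets which increase with $t$, and let $u_t\in GSBD^2(\Om)$ satisfy $\HH^1(J_{u_t}\setminus K_t)=0$. Then
\[
\limsup_{t\to\infty}t^{-2/3}\big(\G_t(u_t)+\mu\HH^1(K_t\setminus J_{u_t})\big)>C_{\rm hex}|\Om|.
\]
\end{cor}

\begin{rem}
The results are asymptotic. We do not prove that a honeycomb is an exact minimizer at a finite load. Since the honeycomb displacement opens its cracks in the normal direction, Theorem \ref{thm:main} remains true under the non-interpenetration constraint $[u]\cdot\nu_u\ge0$.
\end{rem}

\subsection{Strategy of proof}

At the scale $\ell_t$ the film becomes infinitely stiff. It breaks into fragments which shrink freely, and the energy reduces to that of Theorem \ref{thm:geo}.

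Each of the two terms of that energy is related to a classical theorem. Fejes T\'oth \cite{FT} proved that hexagons minimize the sum of the second moments when the number of cells is given. Hales \cite{H} proved that they minimize length when all cells have the same area; see \cite{CM} for a quantitative version and \cite{BF} for Cheeger clusters. These theorems cannot simply be added. Our cells have free areas, and unequal areas can shorten a network. Hales bounds the length from below by $\sqrt[4]{12}\sum\min(|F|,1)$, which loses to first order in the dispersion of the areas, whereas the moments gain only to second order. Bourne, Peletier and Theil \cite{BPT} and Bourne and Cristoferi \cite{BC} allow free areas, but their surface term is a function of the areas alone, so that the optimal cells are convex polygons.

We therefore prove a lower bound on the length which loses only to second order, with a small enough constant (Proposition \ref{prop:net}). Its framework is that of Hales: small cells are removed, and one adds to the perimeter of each cell a multiple of its number of edges and of the truncated areas cut off by their chords. The new ingredient is Lemma \ref{lem:stretch}. Stretching each edge perpendicularly to its chord interpolates between the isoperimetric inequalities for polygons and for curves. This gives a quadratic gain in the areas cut off by the chords, whatever the lengths of the chords, and the remaining estimates can be checked by hand.

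The moments are estimated through a power diagram, as in \cite{BPT,BC}, with a truncation which takes care of very small cells. Finally, we return to $\G_t$ and $\G_{t,\e}$ by looking at the configuration from a random point, following Sandier and Serfaty \cite{SS}. The limit is a stationary random pattern of least energy, and we show that it is a honeycomb.

\subsection{Organisation of the paper}

Section \ref{sec:2} states the known results that we use. Section \ref{sec:3} proves Theorem \ref{thm:geo} and a stability estimate. Section \ref{sec:4} identifies the minimal energy, through a compactness result, a lower bound and an upper bound. Section \ref{sec:5} deals with the convergence of minimizers.

\section{Notation and preliminaries}\label{sec:2}

\noindent\textbf{Constants.} We write $|E|$ for the area of $E$. A \emph{unit hexagon} is an open regular hexagon $H$ of area $1$, and $\sigma H$ is its dilation by $\sigma$ about its centre. Its perimeter is $2p$, where $p:=\sqrt[4]{12}<1.8613$. For $N\ge3$, the regular $N$-gon of area $1$ has perimeter $2p\rho_N$ and second moment $c_N$ about its centre, where
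\[
\rho_N:=\frac1p\sqrt{N\tan\frac\pi N},\qquad c_N:=\frac1{2N}\Big(\cot\frac\pi N+\frac13\tan\frac\pi N\Big)\ge\frac1{2\pi}.
\]
We set
\[
\rho_\infty:=\frac{\sqrt\pi}p>0.9523,\qquad\lambda:=\frac p{2c_6},\qquad e_*:=\frac{3p}2=\Big(\frac{15\lambda}4\Big)^{1/3}.
\]
The centroid of a bounded set $F$ of positive area is $b_F$, and $\mathcal I(F):=\int_F|y-b_F|^2dy$.

\medskip\noindent\textbf{Curves and polygons.} The signed area of a closed curve is the integral of its winding number. The following facts are classical; see \cite{Bl} for the first two and \cite{FT,Gr} for the others. Curves and polygonal lines may intersect themselves.
\begin{itemize}
\item[(P1)] A closed curve with signed area $a\ge0$ has length at least $2p\rho_\infty\sqrt a$.
\item[(P2)] A closed polygonal line with $N\ge3$ sides and signed area $a>0$ has length at least $2p\rho_N\sqrt a$. Equality holds only for the positively oriented regular $N$-gon.
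\item[(P3)] Let $V$ be a convex $N$-gon, $b\in\R^2$ and $\psi$ a nonincreasing function. Then $\int_V\psi(|y-b|)\,dy\le\int_{V^*}\psi(|y|)\,dy$, where $V^*$ is the regular $N$-gon centred at $0$ with $|V^*|=|V|$.
\item[(P4)] If a square is tiled by convex polygons with $N_1,\dots,N_m$ sides, then $\sum(N_j-6)\le0$.
\end{itemize}

\medskip\noindent\textbf{Generalized functions of bounded deformation.} Let $O$ be a bounded Lipschitz open set. The space $GSBD^2(O)$ consists of the maps in the space $GSBD(O)$ of \cite{DM} with $e(v)\in L^2$ and $\HH^1(J_v)<\infty$.
\begin{itemize}
\item[(G1)] If $\|v_j\|_{L^2}+\|e(v_j)\|_{L^2}+\HH^1(J_{v_j})$ is bounded, then a subsequence converges a.e.\ to some $v\in GSBD^2(O)$, with $e(v_j)\rightharpoonup e(v)$ and $\HH^1(J_v)\le\liminf\HH^1(J_{v_j})$ \cite[Theorem 11.3]{DM}. In particular $\G_t$ has a minimizer.
\item[(G2)] If $v\in GSBD^2(O)$ and $e(v)=0$, then $v$ equals an infinitesimal rigid motion on each set of a Caccioppoli partition of $O$, whose interfaces coincide with $J_v$ up to an $\HH^1$-null set (see \cite{CGP} in $SBD$ and \cite{Fr} in $GSBD^2$).
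\item[(G3)] A finite Caccioppoli partition of $O$ is the $L^1$ limit of polygonal partitions with the same labels, with convergence of the total length of the interfaces \cite{BCG}.
\end{itemize}

\medskip\noindent\textbf{Adaptive finite elements.} Let $\e_j\to0$, and let $v_j$ be continuous and piecewise affine on triangulations covering $O$ with angles at least $\theta_0$ and edge lengths in $[\e_j,\omega_j]$, where $\omega_j\to0$. Let $\mathbf B$ be a symmetric positive definite tensor, and assume that $\mathcal F_j:=\e_j^{-1}\int_Of(\e_j\mathbf Be(v_j):e(v_j))\,dx$ is bounded.
\begin{itemize}
\item[(D1)] There are sets $D_j$ with $|D_j|\to0$ such that $\tilde v_j:=v_j\mathbf 1_{O\setminus D_j}$ has $\|e(\tilde v_j)\|_{L^2(O')}+\HH^1(J_{\tilde v_j}\cap O')$ bounded, for each open $O'\Subset O$ \cite[proof of Proposition 3.1]{BB}.
\item[(D2)] If $v_j\to v$ in measure, then $v\in GSBD^2(O)$ and, by \cite[Theorem 1.3]{BB},
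\[
\liminf_{j\to\infty}\mathcal F_j\ge\int_O\mathbf Be(v):e(v)\,dx+\kappa\sin\theta_0\,\HH^1(J_v).
\]
\end{itemize}

\section{The honeycomb inequality}\label{sec:3}

By scaling, it suffices to prove Theorem \ref{thm:geo} for $\Lambda=\lambda$. The optimal hexagon then has area $1$. A cell of area $a$ will be charged $\frac p2q(a)$ for length and $\frac p2(3a-q(a))$ for its moment, where
\[
q_0(a):=3a-a^2+0.03(a-1)^2=1+a-0.97(a-1)^2
\]
and
\[
q(a):=\min\big\{7a,\ q_0(\min(a,3/2))\big\}.
\]
The function $q$ is nondecreasing and Lipschitz, with $q(0)=0$, $q(1)=2$ and $q(a)=2.2575$ for $a\ge3/2$. We record the estimates
\begin{gather}
q(a)\le2\sqrt a,\qquad q(a)\le1+a,\qquad q(a)\le\tfrac a2+1.565,\label{eq:q1}\\
q(a)\le1+a-0.8(a-1)^2\quad\text{if }a\le1.35^2,\label{eq:q2}\\
1.9r-q(r^2)\ge\begin{cases}1.16\,r&\text{if }0\le r\le0.2,\\0.12&\text{if }0.2\le r\le2/3,\\-0.1015&\text{if }r\ge2/3.\end{cases}\label{eq:q3}
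\end{gather}
The first bound in \eqref{eq:q1} follows from $7a\le2\sqrt a$ for $\sqrt a\le2/7$ and from the identity
\[
2r-q_0(r^2)=(r-1)^2(0.97r^2+1.94r-0.03).
\]
The other bounds in \eqref{eq:q1} and \eqref{eq:q2} compare quadratic polynomials. For the first line of \eqref{eq:q3}, note that $q(r^2)/r\le\min\{7r,\,0.03/r+2.94r\}\le0.74$. For the second, $1.9r-q_0(r^2)$ is concave on $[0.2,2/3]$ and exceeds $0.12$ at both ends. For the third, the identity gives $1.9r-q_0(r^2)\ge1.69(r-1)^2-0.1r\ge-0.1015$, and $1.9r>2.2575$ when $r^2\ge3/2$.

\subsection{The inequality for one cell}

Let $\gamma$ be a closed polygonal curve, of length $pL$ and signed area $a>0$, divided into $N\ge1$ consecutive arcs. Let $\alpha_i$ be the signed area of the closed curve formed by the $i$-th arc and its chord. The polygonal line formed by the chords has signed area
\[
a_0=a-\sum_i\alpha_i .
\]
With $\alpha_i^\pm$ the positive and negative parts of $\alpha_i$, we set
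\[
\tau^\pm:=\sum_i\min\{\alpha_i^\pm,1/4\},\qquad\Delta(\gamma):=L+\tau^+-\tau^-+0.036(N-6)-q(a).
\]
Applying (P1) to an arc of length $l_i$ together with its mirror image in the chord gives $|\alpha_i|\le l_i^2/(2\pi)$. Hence
\begin{equation}\label{eq:dido}
\min\{|\alpha_i|,1/4\}\le\tfrac12\sqrt{|\alpha_i|}\le\frac{l_i}5\le\frac38\,\frac{l_i}p .
\end{equation}

\begin{lem}[Stretching]\label{lem:stretch}
Assume that $N\ge3$, $0<z\le a_0$, $0\le\beta\le\sum_i|\alpha_i|$ and $\beta\le1/2$. Then
\[
L\ge2\rho_N\sqrt z+8\beta^2\Big(\rho_\infty\sqrt{z+1/2}-\rho_N\sqrt z\Big).
\]
\end{lem}

\begin{proof}
For $\sigma\ge0$, apply to the $i$-th arc the affine map which fixes the line of its chord and multiplies the normal coordinate by $\sigma$ if $\alpha_i\ge0$, and by $-\sigma$ otherwise. If the chord is a point, use any line through it. The endpoints do not move, so we obtain a closed curve. Its signed area is $a_0+\sigma\sum|\alpha_i|$. Its length $pL(\sigma)$ is a sum of terms $\sqrt{h^2+\sigma^2v^2}$, one for each segment, and is therefore a concave function of $\sigma^2$. Thus, for $\sigma\ge1$,
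\[
L=L(1)\ge(1-\sigma^{-2})L(0)+\sigma^{-2}L(\sigma).
\]
Now $pL(0)$ is at least the total length of the chords, so $L(0)\ge2\rho_N\sqrt z$ by (P2). Also $L(\sigma)\ge2\rho_\infty\sqrt{z+\sigma\beta}$ by (P1). If $\beta>0$, choose $\sigma=1/(2\beta)$. If $\beta=0$, the claim is (P2).
\end{proof}

\begin{lem}\label{lem:cell}
Assume that
\begin{equation}\label{eq:short}
L\le0.51\,Nq(a).
\end{equation}
Then $N\ge2$ and $\Delta(\gamma)\ge0$. Moreover, for each $\delta\in(0,1)$ there is $\epsilon_\delta>0$ such that, if $\Delta(\gamma)<\epsilon_\delta\,q(a)$, then for some unit hexagon $H$ the curve $\gamma$ lies in $(1+\delta)H\setminus(1-\delta)H$ and winds once around $(1-\delta)H$.
\end{lem}

\begin{proof}
We write $\Delta=\Delta(\gamma)$, $n=6-N$, $r=\sqrt a$ and $w=\sqrt{a+2\tau^-}$. Reflecting in their chords the arcs with $\alpha_i<0$ preserves the length and adds $2\sum\alpha_i^-$ to the area. By (P1),
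\begin{equation}\label{eq:iso}
L\ge1.9\,w\ge1.9\,r.
\end{equation}
Together with \eqref{eq:short} and $q(a)\le2r$, this gives $N\ge2$.

If $L\ge4$, then \eqref{eq:dido} gives $\Delta\ge\frac58L-0.144-2.2575\ge0.09$. We may thus assume that $L<4$, so that $w<2.11$.

We use \eqref{eq:iso} in two ways. Since $\tau^-=(w^2-a)/2$, the last bound in \eqref{eq:q1} gives
\begin{equation}\label{eq:A}
\Delta\ge0.24-\tfrac12(w-1.9)^2+\tau^+-0.036n .
\end{equation}
Since $1.9w-\tau^-=1.9r+\tau^-\big(\frac{3.8}{r+w}-1\big)$, we also have
\begin{equation}\label{eq:B}
\Delta\ge1.9r-q(a)+\tau^++\tfrac13\tau^--0.036n\qquad\text{if }r+w\le2.8 .
\end{equation}

\medskip\noindent\textbf{Step 1: small cells.} Let $r\le2/3$, so that \eqref{eq:B} applies. If $r\le0.2$, then $q(a)\le0.74r$ by \eqref{eq:q3}, and \eqref{eq:short} and \eqref{eq:iso} force $N\ge6$. Hence $\Delta\ge r\ge q(a)$. If $0.2\le r\le2/3$, then $q(a)\le1.9r-0.12\le1.72r$, which forces $N\ge3$. Hence $\Delta\ge0.12-0.108=0.012$.

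From now on we assume that $r>2/3$ and $\Delta\le0.003$.

\medskip\noindent\textbf{Step 2: first reductions.} If $N=2$, then $a_0=0$, so $\sum\alpha_i^+\ge a>1/4$ and $\tau^+\ge1/4$. Hence $\tau^+-0.036n\ge-0.108$ for every $N\ge2$, and $\tau^+-0.036n\ge-0.072$ for $N\ne3$. As $w<2.11$, inequality \eqref{eq:A} yields
\[
w<1.4,\qquad\text{and}\qquad w<1.35\ \text{ if }N\neq3.
\]
So \eqref{eq:B} applies, and with \eqref{eq:q3} it gives
\begin{equation}\label{eq:tau}
\tau^++\tfrac13\tau^-\le q(a)-1.9r+0.036n+0.003\le0.1045+0.036n .
\end{equation}
Since $n\le4$, we get $\tau^+<1/4$. This excludes $N=2$ and shows that no positive $\alpha_i$ is truncated. Since the right-hand side must be nonnegative, $N\le8$. Therefore $3\le N\le8$ and
\[
z:=a-\tau^++\tau^-\le a_0 .
\]
Clearly $z\le w^2$. We claim that $z\ge4/9$. This is obvious if $a\ge3/2$. Otherwise the first inequality in \eqref{eq:tau} gives
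\[
z\ge1.9r-1.111+0.97(r^2-1)^2 .
\]
The right-hand side exceeds $0.45$ at $r=2/3$, and its derivative $1.9+3.88r(r^2-1)$ is positive for $r>0$. The claim follows.

Set $x=a-1$ and $S_N=\rho_N^2-1-0.036n$. Since $\tau^+-\tau^-=a-z$, we have the identity
\begin{equation}\label{eq:id}
\Delta=\big[L-2\rho_N\sqrt z\,\big]+\big[1+a-q(a)\big]+S_N-(\sqrt z-\rho_N)^2 .
\end{equation}
The first bracket is nonnegative by (P2). The second is nonnegative by \eqref{eq:q1}, and is at least $0.8x^2$ for $N\ne3$ by \eqref{eq:q2}. The values of the constants, rounded down, are as follows.
\[
\begin{array}{c|cccccc}
N&3&4&5&6&7&8\\\hline
\rho_N&1.2247&1.0745&1.0240&1&0.9864&0.9780\\
S_N&0.3920&0.0827&0.0126&0&0.0091&0.0285
\end{array}
\]

\medskip\noindent\textbf{Step 3: $N=3$ and $N=4$ are impossible.} If $N=3$, then $|\sqrt z-\rho_3|\le0.56$, and \eqref{eq:id} gives $\Delta\ge0.07$. If $N=4$ and $z\ge1$, then $|\sqrt z-\rho_4|\le0.276$, so $\Delta\ge0.006$. If $N=4$ and $z<1$, we use $1+\sqrt z\ge5/3$ and $\tau^+\le0.1765$ to get
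\[
0\le\rho_4-\sqrt z\le0.0746+0.6(|x|+\tau^+)\le0.1805+0.6|x|.
\]
By the Cauchy--Schwarz inequality the square of the right-hand side is at most $0.1805^2/0.55+0.8x^2$. Hence $\Delta\ge0.02$. Each case contradicts $\Delta\le0.003$.

\medskip\noindent\textbf{Step 4: $5\le N\le8$.} By \eqref{eq:tau}, $\beta:=\tau^++\tau^-\le3\cdot0.1405<1/2$, so Lemma \ref{lem:stretch} applies. The function $8(0.9523\sqrt{z+1/2}-1.0241\sqrt z)$ is decreasing. It exceeds $1.1$ at $z=1$ and $0.5$ at $z=1.35^2$. Therefore
\[
L-2\rho_N\sqrt z\ge g\beta^2,\qquad\text{where }g:=1.1\text{ if }z\le1\text{ and }g:=0.5\text{ if }z>1.
\]
The table shows that $(1-\rho_N)^2\le0.05\,S_N$. Moreover
\[
|\sqrt z-\rho_N|\le\frac{|x|+\beta}{1+\sqrt z}+|1-\rho_N|.
\]
The Cauchy--Schwarz inequality then gives
\[
(\sqrt z-\rho_N)^2\le\Big[\frac{1/0.8+1/g}{(1+\sqrt z)^2}+0.05\Big]\big(0.8x^2+g\beta^2+S_N\big).
\]
The bracket is at most $0.36\cdot2.16+0.05$ if $z\le1$, and at most $0.25\cdot3.25+0.05$ if $z>1$. Both numbers are below $0.9$, so \eqref{eq:id} yields
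\begin{equation}\label{eq:final}
\Delta\ge0.1\big(0.8x^2+0.5\beta^2+S_N\big)\ge0 .
\end{equation}

\medskip\noindent\textbf{Step 5: almost equality.} Consider a sequence of curves satisfying \eqref{eq:short} with $\Delta/q(a)\to0$. By the previous steps, eventually $N=6$, and $x,\beta\to0$. Hence $a_0\to1$ and $L\to2$. After translations and extraction, the polygonal lines of the chords converge to a closed line with six sides, signed area $1$ and length at most $2p$. By (P2) it is the boundary of a unit hexagon, and its length is $2p$. So the length of each arc exceeds that of its chord by $o(1)$, and the arcs converge uniformly to the sides of this hexagon. This proves the last assertion.
\end{proof}

\subsection{The length of a network}

A \emph{network} is a finite union $K$ of closed segments. Its \emph{faces} are the bounded components of $\R^2\setminus K$. We set
\[
Q(K):=\frac p2\sum_{F\text{ face of }K}q(|F|),\qquad\D(K):=\HH^1(K)-Q(K).
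\]
Below, $C$ denotes universal constants, and $C_\delta$ denotes constants depending only on $\delta$.

\begin{prop}\label{prop:net}
Every network satisfies $\D(K)\ge0$. Moreover, if $\delta>0$ is smaller than a universal constant, there are distinct faces $F_1,\dots,F_m$ of $K$ and unit hexagons $H_1,\dots,H_m$, with $m\ge0$, such that the sets $(1-\delta)H_i$ are pairwise disjoint and contained in the convex hull of $K$,
\begin{equation}\label{eq:close}
F_i\subset(1+\delta)H_i,\qquad|(1-\delta)H_i\setminus F_i|\le C\delta,
\end{equation}
and
\begin{equation}\label{eq:rest}
\sum_{F\notin\{F_1,\dots,F_m\}}q(|F|)\le C\delta m+C_\delta\,\D(K).
\end{equation}
\end{prop}

\begin{rem}
Since $q(a)\ge2\min(a,1)$, it follows that $\HH^1(K)\ge\sqrt[4]{12}\sum_F\min(|F|,1)$. This is the honeycomb theorem of \cite{H} for finite polygonal networks.
\end{rem}

\begin{proof}
\textbf{Step 1: removal of edges.} We regard $K$ as a plane graph. Among its subgraphs, the empty one included, let $K'$ minimize $\frac{50}{51}\HH^1(K')-Q(K')$. Comparison with $K$ gives
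\begin{equation}\label{eq:Kprime}
\D(K)\ge\D(K')+\tfrac1{51}\HH^1(K\setminus K'),\qquad Q(K)\le Q(K')+\HH^1(K\setminus K').
\end{equation}
Every edge of $K'$ separates two different components of $\R^2\setminus K'$, since otherwise it could be removed without changing $Q$. We erase the vertices of degree two, keeping one on each component which is a simple closed curve, and we call \emph{arcs} the resulting edges.

Let $e$ be an arc on the boundary of a face $G$ of $K'$. Removing $e$ merges $G$ with another component of the complement. Since $q$ is nondecreasing, $Q$ decreases by at most $\frac p2q(|G|)$. By minimality,
\begin{equation}\label{eq:edge}
\HH^1(e)\le0.51\,p\,q(|G|).
\end{equation}

\medskip\noindent\textbf{Step 2: summation over the faces.} Let $G$ be a face of $K'$ and let $\Gamma$ be the component of $K'$ which contains its outer boundary. Denote by $\widehat G$ the face of $\Gamma$ containing $G$; it is $G$ with its holes filled. Each face of each component arises in this way from exactly one $G$. The positively oriented boundary of $\widehat G$ is a closed curve with signed area $|\widehat G|\ge|G|$, made of $N(\widehat G)$ arcs, all of which bound $G$. By \eqref{eq:edge} it satisfies \eqref{eq:short}. So Lemma \ref{lem:cell} applies, and we write $\Delta(\widehat G)\ge0$ for its deficit.

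In particular $N(\widehat G)\ge2$. Hence no component $\Gamma$ is a simple closed curve, and all vertices have degree at least three. Euler's formula then gives $\sum(N(\widehat G)-6)\le0$, the sum being over the faces of $\Gamma$.

An arc shared by two faces of $\Gamma$ is traversed in opposite directions, so its contributions to $\tau^+-\tau^-$ cancel. Let $P_\Gamma$ be the total length of the other arcs, which border the unbounded component of $\R^2\setminus\Gamma$. By \eqref{eq:dido} they contribute at most $\frac38P_\Gamma/p$. Therefore
\[
\sum_{\widehat G}\Delta(\widehat G)\le\frac{2\HH^1(\Gamma)-P_\Gamma}p+\frac38\,\frac{P_\Gamma}p-\sum_{\widehat G}q(|\widehat G|).
\]
We sum over $\Gamma$ and use $q(|G|)\le q(|\widehat G|)$ and \eqref{eq:Kprime}. This gives
\begin{equation}\label{eq:sum}
\D(K)\ge\frac p2\sum_G\Delta(\widehat G)+\frac5{16}\sum_\Gamma P_\Gamma+\frac1{51}\HH^1(K\setminus K')\ge0 .
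\end{equation}

\medskip\noindent\textbf{Step 3: stability.} Set $X(G):=\HH^1(K\cap G)+\HH^1(\partial G\cap\widehat G)$. The second term is the length of the boundaries of the holes of $G$. So $\sum_GX(G)\le C\D(K)$ by \eqref{eq:sum}, and $|\widehat G\setminus G|\le X(G)^2$ by (P1).

Let $G_1,\dots,G_m$ be the faces of $K'$ with $X(G)\le\delta$ and $\Delta(\widehat G)<\epsilon_\delta\,q(|\widehat G|)$. As $q$ is bounded, \eqref{eq:sum} gives
\begin{equation}\label{eq:bad}
\sum_{G\notin\{G_1,\dots,G_m\}}q(|G|)\le C_\delta\,\D(K).
\end{equation}
By Lemma \ref{lem:cell} there are unit hexagons with $(1-\delta)H_i\subset\widehat G_i\subset(1+\delta)H_i$. Two filled faces are either disjoint, or one lies in a hole of the other. The holes of $G_i$ have area at most $\delta^2$, so the sets $\widehat G_i$ are pairwise disjoint.

Up to a null set, $(1-\delta)H_i$ is partitioned by the set $\widehat G_i\setminus G_i$ and by the faces of $K$ contained in $G_i$. The interfaces have length at most $\delta$. By the relative isoperimetric inequality in a hexagon, one of these sets covers $(1-\delta)H_i$ up to an area $C\delta$. It cannot be $\widehat G_i\setminus G_i$, so it is a face $F_i\subset G_i$ of $K$. This proves \eqref{eq:close}.

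Finally $q(|F_i|)\ge q(|G_i|)-C\delta$, because $q$ is Lipschitz. Together with the second inequality in \eqref{eq:Kprime}, with \eqref{eq:sum} and with \eqref{eq:bad}, this gives \eqref{eq:rest}.
\end{proof}

\subsection{The second moments}

\begin{prop}\label{prop:mom}
Let a square $W$ be partitioned into finitely many measurable sets $F_j$ of areas $a_j>0$. Then
\[
\lambda\sum_j\mathcal I(F_j)\ge e_*|W|-\frac p2\sum_jq(a_j)+\frac p{20}\sum_{a_j\ge2}a_j .
\]
\end{prop}

\begin{proof}
\textbf{Step 1: one polygon.} Let $V$ be a convex $N$-gon, $b\in\R^2$ and $0<h\le h_*$. We claim that
\begin{equation}\label{eq:poly}
\int_V\max\{h-|y-b|^2,-h_*\}\,dy\le\frac{h^2}{4c_N}.
\end{equation}
By (P3) we may assume that $V$ is regular and centred at $b$. The integral is then a function $\Psi(v)$ of the area $v$. Its derivative is a fixed weighted average of the integrand over $\partial V$, which is nonincreasing in $v$. So $\Psi$ is concave.

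As long as the squared circumradius is at most $h+h_*$, we have $\Psi(v)=hv-c_Nv^2$. This polynomial is stationary at $v=h/(2c_N)$. There the squared circumradius equals $h(1+T)/(1+T/3)$, with $T=\tan^2(\pi/N)\le3$, and so is at most $2h$. Hence $\Psi$ is maximal at that point, which proves \eqref{eq:poly}.

\medskip\noindent\textbf{Step 2: a numerical inequality.} For all $N\ge3$ and $\xi\in\R$,
\begin{equation}\label{eq:num}
\frac{c_6}{c_N}\,\xi^2\le\xi^2+0.03(\xi-1)^2+0.006(N-6).
\end{equation}
Indeed $c_6/c_N-1\le d_N$, with $d_N=-0.16,\,-0.037,\,-0.009,\,0,\,0.004$ for $N=3,\dots,7$ and $d_N=0.008$ for $N\ge8$. The maximum of $d_N\xi^2-0.03(\xi-1)^2$ is $0.03\,d_N/(0.03-d_N)$. It is at most $-0.025,\,-0.016,\,-0.006,\,0,\,0.005,\,0.011$ respectively.

\medskip\noindent\textbf{Step 3: the power diagram.} Call $j$ \emph{small} if $q(a_j)=7a_j$. For the other indices set
\[
\xi_j:=\min\{a_j,3/2\}\ \text{ if }a_j<2,\qquad\xi_j:=2\ \text{ if }a_j\ge2,\qquad h_j:=2c_6\xi_j .
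\]
With $h_*:=4c_6$, define
\[
\Phi(y):=\max\Big\{\max_{j\text{ not small}}\big(h_j-|y-b_{F_j}|^2\big),\,-h_*\Big\}.
\]
The functions under the inner maximum differ by affine functions. Hence $W$ is tiled by convex polygons $V_j$, some possibly empty, such that the inner maximum is attained by the index $j$ on $V_j$. By \eqref{eq:poly}, \eqref{eq:num} and (P4),
\[
\int_W\Phi\,dy\le c_6\sum_{j\text{ not small}}\big(\xi_j^2+0.03(\xi_j-1)^2\big).
\]
(If all indices are small, this is trivial.) On the other hand, $\int_{F_j}\Phi\,dy\ge h_ja_j-\mathcal I(F_j)$ if $j$ is not small, and $\int_{F_j}\Phi\,dy\ge-h_*a_j$ if it is. Therefore
\[
\frac1{c_6}\sum_j\mathcal I(F_j)\ge\sum_{j\text{ not small}}\big(2\xi_ja_j-\xi_j^2-0.03(\xi_j-1)^2\big)-4\sum_{j\text{ small}}a_j .
\]
If $a_j<2$, the term of index $j$ equals $3a_j-q(a_j)$. If $a_j\ge2$, it equals $4a_j-4.03\ge3.1a_j-q(a_j)$. It remains to multiply by $\lambda c_6=p/2$.
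\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geo}]
For $\Lambda=\lambda$, add the inequality $\D(K)\ge0$ to that of Proposition \ref{prop:mom}. The general case follows by scaling.
\end{proof}

\subsection{Fragmented displacements}

We say that $U\in GSBD^2(O)$ is \emph{fragmented} if $e(U)=-I$ a.e., and we then set
\[
\mathcal E(U;O):=\HH^1(J_U\cap O)+\lambda\int_O|U|^2\,dy .
\]
For $\eta\in(0,1)$, an \emph{$\eta$-fragment} of $U$ is an open regular hexagon $H\subset O$, with centre $c$, such that
\[
1-\eta<|H|\le1,\qquad\int_H\min\{1,|U(y)-(c-y)|\}\,dy<\eta .
\]
Let $Z_\eta(U;E)$ be the infimum of $|E\setminus\bigcup_iH_i|$ over the finite families of pairwise disjoint $\eta$-fragments. It is nonincreasing in $\eta$, and upper semicontinuous with respect to the local convergence in measure of $U$.

\begin{prop}\label{prop:frag}
Let $U$ be fragmented in a square $W$ of side $R$. Then
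\[
D:=\mathcal E(U;W)+4R-e_*R^2\ge0 .
\]
Moreover, for each $\eta\in(0,1)$ there is $C_\eta$, independent of $U$ and $R$, such that $Z_\eta(U;W)\le\eta R^2+C_\eta D$.
\end{prop}

\begin{proof}
We may assume that $U\in L^2$. By (G2), $v(y):=U(y)+y$ is piecewise rigid on a Caccioppoli partition. We replace $v$ by $0$ on all but finitely many of its sets, and then apply (G3). This gives networks $K_j$, with $\partial W\subset K_j\subset\overline W$, and maps $v_j\to v$ in measure which are rigid on each face of $K_j$, such that
\[
\limsup_{j\to\infty}\Big(\HH^1(K_j)+\lambda\int_W|v_j-y|^2dy\Big)\le\mathcal E(U;W)+4R .
\]
For large $j$, every $\eta/2$-fragment of $v_j-y$ is an $\eta$-fragment of $U$. So it suffices to treat a map $v$ which is rigid on the faces of a network $K$, with $D$ replaced by $\HH^1(K)+\lambda\int_W|v-y|^2dy-e_*R^2$.

On a face $F$ we have $v=c+S(y-b_F)$ with $S$ skew symmetric. Hence $v-b_F$ and $y-b_F$ are orthogonal in $L^2(F)$, and $\int_F|v-y|^2dy=\mathcal I(F)+\int_F|v-b_F|^2dy$. Proposition \ref{prop:mom} gives
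\begin{equation}\label{eq:D}
D\ge\D(K)+\frac p{20}\sum_{|F|\ge2}|F|+\lambda\sum_F\int_F|v-b_F|^2dy\ge0 .
\end{equation}

Let $\delta$ be small and let $F_i$, $H_i$ be given by Proposition \ref{prop:net}. Note that $m\le2R^2$. Since $q(a)\ge a$ for $a\le2$, it follows from \eqref{eq:rest} and \eqref{eq:D} that the other faces have total area at most $C\delta R^2+C_\delta D$. By \eqref{eq:close}, $|F_i\setminus(1-\delta)H_i|\le C\delta$, and $b_{F_i}$ is within $C\delta$ of the centre of $H_i$. By \eqref{eq:D}, $\int_{F_i}|v-b_{F_i}|^2dy\le\delta^2$ except for at most $C_\delta D$ indices. For all the remaining indices, $(1-\delta)H_i$ is a $C\delta$-fragment. These disjoint hexagons cover $W$ up to an area $C\delta R^2+C_\delta D$. We conclude by taking $\delta$ equal to a small multiple of $\eta$.
\end{proof}

\section{The minimal energy}\label{sec:4}

We treat the continuous and the discrete energies together. Set
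\[
s_t:=\Big(\frac{\lambda\mu}{kt^2}\Big)^{1/3}=\frac{3\ell_t}p,\qquad M_t:=\frac{t^2s_t}\mu\to\infty,\qquad\Om_t:=\frac\Om{s_t}.
\]
To a displacement $u_t$ we associate
\[
U_t(y):=\frac{u_t(s_ty)}{ts_t},\qquad v_t(y):=U_t(y)+y,\qquad\varphi_t:=\lambda|U_t|^2\LL^2\res\Om_t,
\]
and a measure $\nu_t$ on $\Om_t$. In the continuous case it is
\[
\nu_t:=M_t\,\A e(v_t):e(v_t)\,\LL^2+\HH^1\res J_{v_t}.
\]
In the discrete case, with $\e_t':=\e_t/s_t$, it is
\[
\nu_t:=\frac1{\mu\e_t'}\,f\big(\e_t'\,\mu M_t\,\A e(v_t):e(v_t)\big)\LL^2 ,
\]
and the mesh of $v_t$ has edge lengths between $\e_t'$ and $\omega(\e_t)/s_t\to0$. In both cases the energy of $u_t$ equals $\mu s_t(\nu_t+\varphi_t)(\Om_t)$. Since $\mu s_te_*|\Om_t|=C_{\rm hex}t^{2/3}|\Om|$, we have to compare $(\nu_t+\varphi_t)(\Om_t)/|\Om_t|$ with $e_*$.

We extend $U_t$, $\nu_t$ and $\varphi_t$ by zero. Given $t_j\to\infty$, we use the index $j$ in place of $t_j$. For $x\in\R^2$, we denote by $(U_j^x,\nu_j^x,\varphi_j^x)$ the configuration translated by $-x$, so that $U_j^x=U_j(x+\cdot)$. It belongs to the Polish space
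\[
\mathbb X:=H^{-1}_{\rm loc}(\R^2;\R^2)\times\mathcal M^+\times\mathcal M^+,
\]
where $\mathcal M^+$ is the set of nonnegative Radon measures on $\R^2$ with the vague topology.

\subsection{Domain of the limit}

\begin{lem}\label{lem:comp}
Assume that ${\rm dist}(x_j,\R^2\setminus\Om_j)\to\infty$ and that $(U_j^{x_j},\nu_j^{x_j},\varphi_j^{x_j})\to(U,\nu,\varphi)$ in $\mathbb X$. Then $U_j^{x_j}\to U$ locally in measure, $U$ is fragmented in every ball, and
\begin{equation}\label{eq:lsc}
\nu\ge\HH^1\res J_U,\qquad\varphi\ge\lambda|U|^2\LL^2 .
\end{equation}
In the continuous case, every vague limit of a subsequence of $\HH^1\res J_{U_j^{x_j}}$ is also at least $\HH^1\res J_U$.
\end{lem}

\begin{proof}
Put $V_j(y):=U_j^{x_j}(y)+y$ and $V(y):=U(y)+y$. The sequence $V_j$ is bounded in $L^2_{\rm loc}$, because the measures $\varphi_j^{x_j}$ converge. So it converges weakly to $V$ in that space, which gives the second inequality in \eqref{eq:lsc}.

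Let $B$ be a ball. In the continuous case $e(V_j)\to0$ in $L^2(B)$, since $M_j\to\infty$. By (G1), $V_j\to V$ in measure in $B$, $e(V)=0$, and $\HH^1(J_V\cap B)\le\liminf\HH^1(J_{V_j}\cap B)$.

In the discrete case fix $M>0$. Since $f$ is nondecreasing, the energies $\mathcal F_j$ of $V_j$ in $B$ with tensor $\mathbf B=\mu M\A$ are at most $\mu\,\nu_j^{x_j}(B)$ for large $j$. By (D1) and (G1), $V_j\to V$ in measure in $B$. By (D2),
\[
M\int_B\A e(V):e(V)\,dy+\HH^1(J_V\cap B)\le\liminf_{j\to\infty}\nu_j^{x_j}(B).
\]
As $M$ is arbitrary, $e(V)=0$.

In both cases $\HH^1(J_U\cap B)\le\nu(\overline B)$ for every ball, and Besicovitch's differentiation theorem gives $\nu\ge\HH^1\res J_U$. The same argument proves the last assertion.
\end{proof}

\subsection{The lower bound}

\begin{prop}\label{prop:lower}
Assume that $(\nu_j+\varphi_j)(\Om_j)/|\Om_j|\to\bar e<\infty$. Let $X_j$ be a uniformly distributed point of
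\[
\Om_j':=\{x:\ {\rm dist}(x,\R^2\setminus\Om_j)>s_j^{-1/2}\}.
\]
Along a subsequence, $(U_j^{X_j},\nu_j^{X_j},\varphi_j^{X_j})$ converges in law to a random element $(U,\nu,\varphi)$ of $\mathbb X$ whose law is invariant under translations. Almost surely, $U$ is fragmented in every ball and \eqref{eq:lsc} holds. For every open square $W$,
\begin{equation}\label{eq:mean}
\E\big[(\nu+\varphi)(W)\big]\le\bar e\,|W|.
\end{equation}
Finally, $\bar e\ge e_*$.
\end{prop}

\begin{proof}
The indicator function of $s_j\Om_j'$ tends to that of $\Om$ in $L^1$. Hence $|\Om_j'|/|\Om_j|\to1$, and $|\Om_j'\triangle(\Om_j'+h)|/|\Om_j'|\to0$ for each $h\in\R^2$. By Fubini's theorem,
\[
\E\big[(\nu_j^{X_j}+\varphi_j^{X_j})(W)\big]\le|W|\,\frac{(\nu_j+\varphi_j)(\Om_j)}{|\Om_j'|}\longrightarrow\bar e\,|W| .
\]
Bounded subsets of $L^2_{\rm loc}$ are relatively compact in $H^{-1}_{\rm loc}$, so the laws are tight. Any limit is invariant under translations, and it satisfies \eqref{eq:mean} by lower semicontinuity.

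By Skorokhod's theorem we may realize the configurations on one probability space so that they converge almost surely. The $j$-th one is almost surely a translate by a point of $\Om_j'$. So Lemma \ref{lem:comp} applies to almost every realization.

If $W$ has side $R$, then \eqref{eq:lsc}, \eqref{eq:mean} and Proposition \ref{prop:frag} give $\bar eR^2\ge e_*R^2-4R$. Letting $R\to\infty$ yields $\bar e\ge e_*$.
\end{proof}

\subsection{The upper bound}

\begin{prop}\label{prop:upper}
Both $\min\G_t$ and $\inf\G_{t,\e_t}$ are at most $(C_{\rm hex}|\Om|+o(1))\,t^{2/3}$.
\end{prop}

\begin{proof}
For $\G_t$, use $u(y)=t(c_{\mathscr H}(y)-y)$, with $\mathscr H$ a honeycomb of side $\ell_t$. Its elastic energy vanishes, and the total area of the hexagons meeting $\Om$ tends to $|\Om|$.

For $\G_{t,\e}$, with $\e=\e_t$, we construct a periodic mesh. Let
\[
d:=2\e\cos\theta_0\in[\e,2\e],\qquad h:=\e\sin\theta_0,\qquad n:=\lceil\ell_t/d\rceil,
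\]
so that $nd/\ell_t\to1$. We identify $\R^2$ with $\mathbb C$ and start from a honeycomb of side $nd$. We translate the hexagon with centre $c$ by $\zeta c$, where $\zeta:=(h+id/2)/(\sqrt3\,nd)$.

Two hexagons which shared an edge with unit normal $\mathbf n$ are moved apart by $(h+id/2)\mathbf n$. The gap between them is a parallelogram of height $h$, with sides $nd$ and $\e$ and angle $\theta_0$. The three copies of a vertex span an equilateral triangle of side $\e$. At each corner of a hexagon the angles are $2\pi/3$, $\theta_0$, $\pi/3$ and $\pi-\theta_0$, and the hexagons, parallelograms and triangles tile the plane.

We divide each hexagon into equilateral triangles of side $d$. We divide each parallelogram into $2n$ isosceles triangles with base $d$, legs $\e$ and base angles $\theta_0$. The resulting triangulation is conforming and admissible, and each of its nodes belongs to exactly one closed hexagon.

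Let $u(y)=t(c'-y)$ on the hexagon with centre $c'$, and interpolate affinely on the other triangles. Then $e(u)+tI=0$ on the hexagons and $|u|\le tnd$ everywhere. The gaps have area $3ndh+\frac{\sqrt3}2\e^2$ per hexagon. Since $f\le\kappa$, the energy per hexagon is at most
\[
3\mu\,nd+\frac{\sqrt3}2\kappa\e+kt^2\Big(\frac5{12}(nd)^2\cdot\frac{3\sqrt3}2(nd)^2+C\e(nd)^3\Big).
\]
The area per hexagon is $\frac{3\sqrt3}2(nd)^2(1+o(1))$, and $\e/\ell_t\to0$. The claim follows.
\end{proof}

Propositions \ref{prop:lower} and \ref{prop:upper} prove the first assertions of Theorems \ref{thm:main} and \ref{thm:discrete}.

\section{Convergence of minimizers}\label{sec:5}

\subsection{Stationary patterns of least energy}

\begin{prop}\label{prop:rigid}
Assume that $\bar e=e_*$ in Proposition \ref{prop:lower}. Then almost surely there is a honeycomb $\mathscr H$ of unit hexagons such that
\[
U(y)=c_{\mathscr H}(y)-y\ \text{ a.e.},\qquad\nu=\HH^1\res\Gamma_{\mathscr H},\qquad\varphi=\lambda|U|^2\LL^2 .
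\]
\end{prop}

\begin{proof}
Let $W$ be a square of side $R$. By \eqref{eq:lsc}, \eqref{eq:mean} and Proposition \ref{prop:frag},
\[
\E\,Z_\eta(U;W)\le\eta R^2+4C_\eta R .
\]
Fix $\varrho>0$. For every measurable set $E$, Fubini's theorem gives
\[
\int_W|B_\varrho(x)\setminus E|\,dx\le\pi\varrho^2\big(|W\setminus E|+4\varrho R+\pi\varrho^2\big).
\]
We apply this to unions of disjoint $\eta$-fragments and take expectations. By translation invariance,
\[
R^2\,\E\,Z_\eta(U;B_\varrho)\le\pi\varrho^2\big(\eta R^2+4C_\eta R+4\varrho R+\pi\varrho^2\big).
\]
Letting $R\to\infty$, we find $\E\,Z_\eta(U;B_\varrho)\le\pi\varrho^2\eta$. The left-hand side is nonincreasing in $\eta$, so it vanishes for all $\eta$ and $\varrho$.

Thus, almost surely, for each integer $j\ge2$ there are disjoint $1/j$-fragments of $U$ which cover $B_j$ up to an area $1/j$. Their centres are uniformly separated, so along a subsequence these families converge locally. The limit is a tiling of the plane by unit hexagons, and $U(y)=c-y$ on the tile with centre $c$. No vertex lies inside an edge of another tile, because $\pi$ is not a multiple of $2\pi/3$. So the tiles meet edge to edge and form a honeycomb $\mathscr H$, and $J_U=\Gamma_{\mathscr H}$ up to an $\HH^1$-null set.

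The random measure
\[
\chi:=(\nu-\HH^1\res J_U)+(\varphi-\lambda|U|^2\LL^2)
\]
is the sum of two nonnegative measures, and its law is invariant under translations. Hence $\E\,\chi(W)$ is proportional to $R^2$. By \eqref{eq:mean} and Proposition \ref{prop:frag}, it is at most $4R$. Therefore $\chi=0$ almost surely.
\end{proof}

\subsection{Conclusion}

\begin{proof}[End of the proofs of Theorems \ref{thm:main} and \ref{thm:discrete}]
Let $u_t$ be as in either theorem, and let $t_j\to\infty$. By Section \ref{sec:4}, $\bar e=e_*$. We pass to the subsequence and to the almost surely convergent realization used in the proof of Proposition \ref{prop:lower}.

By Lemma \ref{lem:comp} and Proposition \ref{prop:rigid}, almost surely $U_j^{X_j}$ converges locally in measure to the displacement $U$ of a honeycomb $\mathscr H$, and $|U_j^{X_j}|^2\LL^2\to|U|^2\LL^2$ vaguely. Hence the convergence is strong in $L^2_{\rm loc}$.

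Moreover $\nu_j^{X_j}\to\HH^1\res\Gamma_{\mathscr H}$ vaguely. In the discrete case, $\nu_j$ is the rescaling of the measure $m_t$. In the continuous case, the measures $\HH^1\res J_{U_j^{X_j}}$ are bounded above by $\nu_j^{X_j}$, so by the last assertion of Lemma \ref{lem:comp} they have the same limit.

Vague convergence is uniform on the $1$-Lipschitz functions which vanish outside a given ball. Fix $R$ and $\eta$ and scale back. We have shown that the probability that $s_jX_j$ is hexagonal, in the sense of Definition \ref{def:hex}, tends to $1$. Since $s_jX_j$ is uniformly distributed in a subset of $\Om$ whose area tends to $|\Om|$, so does the area of the set of hexagonal points. This holds along a subsequence of every sequence $t_j\to\infty$, and therefore as $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:irr}]
Suppose that the upper limit is at most $C_{\rm hex}|\Om|$. By Theorem \ref{thm:main}, $(u_t,\HH^1\res J_{u_t})$ is asymptotically hexagonal and $\HH^1(K_t\setminus J_{u_t})=o(1/\ell_t)$. By Fubini's theorem, for each $R$,
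\[
\int_\Om\HH^1\big((K_t\setminus J_{u_t})\cap B_{R\ell_t}(x)\big)\,dx=o(\ell_t).
\]
Hence $(u_t,\HH^1\res K_t)$ is asymptotically hexagonal too.

We can therefore find $t_j\to\infty$ and points $x_j$ which are hexagonal for this family at both loads $t_j$ and $2t_j$, with $R=j$ and $\eta=1/j$. We rescale by $\ell_{t_j}$ around $x_j$ and pass to the limit, along a subsequence, in the inequality $\HH^1\res K_{t_j}\le\HH^1\res K_{2t_j}$. This gives honeycombs $\mathscr H$ and $\mathscr H'$, of sides $1$ and $2^{-2/3}$, with $\Gamma_{\mathscr H}\subset\Gamma_{\mathscr H'}$. This is impossible, because $\Gamma_{\mathscr H'}$ contains no segment of length $1$.
\end{proof}

\end{document}
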